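# The Weil–Petersson completion of the space of Blaschke products

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the metric completion of the space of degree $d$ Blaschke products for McMullen's Weil–Petersson metric, for every $d\ge2$. This answers a question of Ivrii. Irrational rotations are at infinite distance. Over each root of unity the completion contains a family of parabolic maps of real dimension $2d-4$. We show that the metric induced on this family is its pressure metric, as in Masur's theorem for Teichmüller space. In contrast with Teichmüller space, degenerations with several parabolic components lose all their moduli: for $d\ge4$ they have a single limit over each root of unity.

## 1. Introduction

The Weil–Petersson metric on the Teichmüller space of a closed surface is incomplete. By a theorem of Masur [Ma], its completion is obtained by adding noded surfaces, and each added stratum inherits the Weil–Petersson metric of a punctured surface. Bridgeman [Br] and McMullen [Mc1] recovered the Weil–Petersson metric as a *pressure metric*, a construction which makes sense on many other deformation spaces.

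One then asks whether Masur's picture persists for pressure metrics. The metrics on cusped Teichmüller and Hitchin spaces [Ka, BCKM] are expected to appear on the boundary strata of a completion. With this motivation, Bianchi and He [BH] constructed pressure metrics on parabolic families of polynomials. They did not relate them to the completion of a hyperbolic component.

In Sullivan's dictionary, Teichmüller space corresponds to the space $\mathcal B_d$ of degree $d$ Blaschke products, on which McMullen [Mc1] defined a Weil–Petersson metric. Ivrii [Iv] proved that the completion of $\mathcal B_2$ contains a point for each root of unity, and conjectured that it contains no other new point. For $d\ge3$, he asked what the completion is, whether the new points are the geometrically finite ones, and what the topology is. In this paper we determine the completion in every degree, and we identify the metric on its top parabolic strata.

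### 1.1. Statement of results

Let $\mathcal B_d$ be the space of Blaschke products $f$ of degree $d\ge 2$ with $f(0)=0$, up to conjugation by rotations. When $f'(0)\ne0$ we write
$$f(\zeta)=e^{i\theta}\zeta\prod_{j=1}^{d-1}\frac{|a_j|}{a_j}\,\frac{a_j-\zeta}{1-\bar a_j\zeta},\qquad a_j=e^{i(x_j+i\epsilon_j)} .$$
We call the $x_j$ *positions* and the $\epsilon_j$ *weights*. We set
$$\epsilon=\sum_j\epsilon_j,\qquad \ell=\sqrt\epsilon,\qquad \lambda=\theta+i\epsilon,\qquad\text{so that } f'(0)=e^{i\lambda}.$$

Let $p/q\in\mathbb Q/\mathbb Z$ be in lowest terms. A sequence *tends to $p/q$* if $\epsilon\to0$ and $\theta-2\pi p/q=o(\ell)$. This means that its multipliers eventually enter every horoball at $e^{2\pi ip/q}$. The *spread* of $f$ is
$$R(f)=\ell^{-1}\max_{j,k}\operatorname{dist}\big(x_j-x_k,\tfrac{2\pi}q\mathbb Z\big).$$
We define a set $\widehat{\mathcal B}_d\supset\mathcal B_d$ with three kinds of points. In each case, convergence is understood after conjugating by suitable rotations.

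**Attracting points.** These are the pairs $(g,S)$, up to rotation, where $g$ is a Blaschke product fixing $0$ with $2\le\deg g\le d$, and $S$ is an effective divisor of degree $d-\deg g$ on the circle. We write $f_n\to(g,S)$ if $f_n\to g$ locally uniformly on $\mathbb D$ and the zeros of $f_n$ converge to those of $g$ together with $S$.

**Parabolic points over $p/q$.** Let $X_q=\mathbb R\times\mathbb Z/q$. These are the pairs $(\sigma,\Delta)$, up to translations of $X_q$, where $\Delta=\sum_j(s_j,m_j)$ is an effective divisor of degree $d-1$ and $\sigma=\sum_j e_j\delta_{(s_j,m_j)}$ is a probability measure. Some $e_j$ may vanish. We denote their set by $\mathcal P_{p/q}$. We write $f_n\to(\sigma,\Delta)$ if $f_n$ tends to $p/q$ and, with
$$x_j=2\pi m_j/q+\ell s_j,\qquad \epsilon_j=\epsilon e_j,\tag{1.1}$$
the corresponding measures and divisors converge to $\sigma$ and $\Delta$. Suitably rescaled, $f_n$ then converges to the parabolic map
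$$T(s,m)=\Big(s-\sum_{j:\,m_j=m}\frac{2e_j}{s-s_j},\ m+p\Big).$$

**Cone points over $p/q$.** These are the limits of the sequences which tend to $p/q$ with $R\to\infty$. There is none for $d=2$. For $d\ge4$ there is one, and all such sequences converge to it. For $d=3$ there are $\lceil q/2\rceil$, one for each component of $(\mathbb R\setminus\frac{2\pi}q\mathbb Z)/2\pi\mathbb Z$ up to sign. A sequence converges to the one whose component eventually contains $\pm(x_1-x_2)$.

The following is our main result.

**Theorem 1.1.** *Let $d\ge2$. A sequence in $\mathcal B_d$ is Cauchy for the Weil–Petersson distance if and only if it converges to a point of $\widehat{\mathcal B}_d$. Two Cauchy sequences are equivalent if and only if they have the same limit. Thus $\widehat{\mathcal B}_d$ is the metric completion of $\mathcal B_d$.*

**Corollary 1.2.** *A sequence whose multipliers tend to an irrational rotation has no Cauchy subsequence. The part of the completion over $p/q$ is compact. For $d\ge4$ it is the one-point compactification of $\mathcal P_{p/q}$.*

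For $d\geq 3$, the new points are therefore not just the geometrically finite ones: the points of $S$, and the points of $\Delta$ without mass, need not be preperiodic. In the opposite direction, when the zeros split into several clusters, each cluster has its own rescaling limit, and the completion forgets the moduli of all of them. For $d=2$, Theorem 1.1 gives the completion predicted by Ivrii.

Let $\mathcal P^\circ_{p/q}\subset\mathcal P_{p/q}$ be the top stratum, where $\sigma$ has $d-1$ atoms. It is an orbifold of real dimension $2d-4$, and we identify its points with the maps $T$. For a tangent vector $v_0=\dot T$, let $\alpha_0$ be the continuous function on $X_q$ whose value at each repelling periodic point is the velocity of that point. We prove in Section 6 that it exists. The variation of the potential $\log T'$ is $\phi_0=(v_0'+T''\alpha_0)/T'$, and the *pressure form* is
$$\|v_0\|_{\mathcal P}^2=\int_{X_q}\phi_0^2\,ds\Big/\int_{X_q}\log T'\,ds .$$
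This is the counterpart at pressure zero of the forms of [BH], which are defined at positive pressure. The equilibrium state is replaced by Lebesgue measure, which is $T$-invariant and infinite.

**Theorem 1.3.** *The pressure form is a continuous Riemannian metric on $\mathcal P^\circ_{p/q}$, and it is the metric induced by the completion. More precisely, if $d_{\mathcal P}$ is its distance, then $d_{\rm WP}(\xi,\xi')/d_{\mathcal P}(\xi,\xi')\to1$ when $\xi\ne\xi'$ tend to a common point of $\mathcal P^\circ_{p/q}$.*

Let us mention some related work. The pairs $(g,S)$ come from McMullen's compactification [Mc2]. The Euclidean boundary of the corresponding hyperbolic component of polynomials is studied in [Lu, CWY]. He and Nie [HN] constructed pressure metrics on hyperbolic components. He, Lee and Park [HLP] showed that $d_{\rm WP}$ is a distance, following the method of [BH]. The spaces of marked Blaschke products used in [Mc2, Iv] are finite branched covers of ours.

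### 1.2. Strategy of the proof

The geometric potential of a Blaschke product fixing $0$ is normalized. Hence the Weil–Petersson form is an $L^2$ norm, a general feature of normalized potentials [GKLM]. We combine this with Hardy space arguments to obtain two lower bounds. The first controls the multiplier uniformly over all rotation numbers. The second shows that, along a short path, the conjugacy is almost Möbius near the zeros.

For the upper bounds, we first reduce to $\theta=2\pi p/q$ by stretching an annulus in the quotient torus. The idea of estimating the norm by the density of the support of a Beltrami coefficient is Ivrii's [Iv]. We then prove that a zero of small weight can be given a definite weight at small cost, however the other zeros are arranged. Finally, well separated clusters can be rescaled independently at almost no cost. We may thus shrink one cluster, deform it while it carries little entropy, and restore it. This produces the cone points. A similar mechanism for Hitchin components appears in [BHMM].

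### 1.3. Organization of the paper

Section 2 contains preliminaries. We prove the lower bounds in Section 3 and the upper bounds in Section 4. Theorem 1.1 is proved in Section 5, and Theorem 1.3 in Section 6.

## 2. Preliminaries

### 2.1. Notations and definitions

Implicit constants depend on $d$, and on $q$ when $p/q$ is fixed. Integrals and $L^r$ norms on $\mathbb T=\mathbb R/2\pi\mathbb Z$ refer to the Lebesgue probability measure.

We view functions of $\zeta\in\mathbb D$ also as functions of $z=x+iy$, with $\zeta=e^{iz}$. Primes denote derivatives in $z$, except in $f'(0)$. We write $f(e^{iz})=e^{iF(z)}$, and call $y(\zeta)=-\log|\zeta|$ the *height* of $\zeta$. The product of the preimages of $X\in \mathbb D$ is a unimodular constant times $X$. Hence
$$\sum_{f(\zeta)=X}y(\zeta)=y(X),\qquad \sum_{f(\zeta)=X}\frac1{\zeta\,\partial_\zeta f}=\frac1X.\tag{2.1}$$

On $\mathbb T$, put $t=x-x_j$ and
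$$g_j=-2\arctan\big(\tanh\tfrac{\epsilon_j}2\cot\tfrac t2\big),\quad P_j=\frac{\sinh\epsilon_j}{\cosh\epsilon_j-\cos t},\quad Q_j=\frac{\sin t}{\cosh\epsilon_j-\cos t}.$$
If $a_j=0$ we set $P_j=1$. With $P=\sum P_j$, we have
$$F=x+\theta+\sum g_j \pmod{2\pi},\quad F'=1+P,\quad \partial_{x_j}F=-P_j,\quad\partial_{\epsilon_j}F=-Q_j .$$
Let $\rho_j=\operatorname{dist}(x,x_j)+\epsilon_j$ and $\rho=\min\rho_j$. If $\epsilon_j\le1$, then
$$P_j\asymp\frac{\epsilon_j}{\rho_j^2},\quad |g_j|\lesssim\frac{\epsilon_j}{\rho_j},\quad|P_j'|\lesssim\frac{\epsilon_j}{\rho_j^3},\quad |Q_j|\lesssim\frac1{\rho_j},\quad|Q_j'|\lesssim\frac1{\rho_j^2}.\tag{2.2}$$
It follows that the Lyapunov exponent $L=\int\log F'$ satisfies $L\asymp\min(1,\ell)$.

### 2.2. The Weil–Petersson form

The map $F$ preserves Lebesgue measure. Its transfer operator $\mathcal L\chi(X)=\sum_{F(x)=X}\chi(x)/F'(x)$ is the adjoint of the isometry $\chi\mapsto\chi\circ F$. It sends the Poisson kernel of $\zeta$ to that of $f(\zeta)$.

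Let $f_t$ be a smooth path, $v=\dot F$ its tangent vector, and $h_t$ the conjugacy from $F$ to $F_t$ on $\mathbb T$. Then $\alpha=\dot h$ is Hölder continuous and is the unique bounded solution of $\alpha\circ F-F'\alpha=v$, namely
$$\alpha=-\sum_{n\ge0}\frac{v\circ F^n}{(F^{n+1})'}.\tag{2.3}$$
The variation of $\log F_t'\circ h_t$ is
$$\phi=\frac{v'+F''\alpha}{F'}=\frac{v'}{F'}+\frac{F''}{F'^2}(\alpha\circ F-v).\tag{2.4}$$
Up to a constant factor, McMullen's form is $\|v\|^2=\operatorname{Var}(\phi)/L$, where $\operatorname{Var}$ is the asymptotic variance for Lebesgue measure [Mc1]. It vanishes along conjugations by rotations. We denote the associated path distance by $d_{\rm WP}$.

Write $-\phi=w+\bar w$ and $\alpha=\int\alpha+A+\bar A$, with $w$ and $A$ holomorphic on $\mathbb D$ and $A(0)=0$. Put $b=A'$. Let $H^2_0$ be the space of Hardy functions vanishing at $0$.

**Lemma 2.1.** *We have $w\in H^2_0$, $\mathcal Lw=0$, and*
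$$\|v\|^2=\|\phi\|_2^2/L=2\|w\|_2^2/L,\qquad b=\sum_{n\ge0}w\circ f^n .$$

*Proof.* Differentiating $\sum_{F(x)=X}1/F_t'(h_tx)=1$ gives $\mathcal L\phi=0$. Thus $\phi$ has mean zero and the $\phi\circ F^n$ are orthogonal. Since $\mathcal L$ preserves $H^2_0$ and its conjugate, $\mathcal Lw=0$.

For smooth $\chi$, put $I(\chi)=-\int\alpha\chi'$. As $(\mathcal L\chi)'=\mathcal L((\chi/F')')$, we have
$$I(\mathcal L\chi)=-\int(v+F'\alpha)(\chi/F')'=I(\chi)+\int\phi\chi .$$
Iterate this with $\chi$ the Poisson kernel of $\zeta$. Since $f^n(\zeta)\to0$, we get $\operatorname{Re}b(\zeta)=\sum\operatorname{Re}w(f^n\zeta)$. ∎

For $E\subset\mathbb D$, let $\mathfrak m(E)=\int_E dA/(1-|\zeta|)$, where $dA$ is Euclidean area. The next lemma is a variant of Ivrii's density estimate.

**Lemma 2.2.** *Let $v$ be induced by an invariant Beltrami coefficient $\mu$ on $\mathbb D$ with $|\mu|\le1$. Suppose that $E\subset f^{-1}E$, that $\mathfrak m(E)<\infty$, and that $\mu$ vanishes outside $\bigcup_N f^{-N}E$. Then $\|w\|_2^2\lesssim\liminf_N\mathfrak m(f^{-N}E)/N$.*

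*Proof.* For a bounded Beltrami coefficient $\nu$, define a holomorphic function $b[\nu]$ vanishing at $0$ by
$$\langle\chi,b[\nu]\rangle=-\frac1\pi\int_{\mathbb D}\nu\,\partial_\zeta\chi\,\frac{dA}\zeta$$
for all polynomials $\chi\in H^2_0$. The infinitesimal conjugacy vanishes at $0$, has $\bar\partial$-derivative $\mu$, and has boundary values $i\zeta\alpha$. So Stokes' formula gives $b=b[\mu]$.

If $|\nu|\le 1_Y$, the Cauchy–Schwarz inequality and the Littlewood–Paley identity give $\|b[\nu]\|_2^2\lesssim1+\mathfrak m(Y)$. By (2.1), $\langle\chi\circ f,b[f^*\nu]\rangle=\langle\chi,b[\nu]\rangle$.

Hence $b_N=b[\mu1_{f^{-N}E}]$ satisfies $\mathcal Lb_N=b_{N-1}$. It follows that $w_N=b_N-b_{N-1}\circ f$ has $\|w_N\|_2^2=\|b_N\|_2^2-\|b_{N-1}\|_2^2$. Since $w_N\to b-b\circ f=w$ locally uniformly, $\|w\|_2^2\le\liminf\|b_N\|_2^2/N$. ∎

### 2.3. Rescaled charts

Suppose that $R(f)$ is bounded and $\epsilon$ is small. We normalize (1.1) by $\sum e_js_j=0$. This determines the rotation up to $\mathbb Z/q$, and can be done smoothly along paths. We use the charts $z=2\pi m/q+\ell s$, and put $\vartheta=(\theta-2\pi p/q)/\ell$.

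In these charts, and away from the points $(s_j,m_j)$, the map $F$ is an analytic function of $s$ and of $(\ell,\vartheta,s_j,e_j)$, including at $\ell=0$. It equals $T$ when $\ell=\vartheta=0$. Along a path, the velocity of the conjugacy in the charts is $\tilde\alpha=(\alpha-\dot\ell s)/\ell$.

On each sheet, $T^q(s)=s-2/s+O(s^{-2})$ is a real rational map with $\operatorname{Im}T^q>\operatorname{Im}s$ on the upper half-plane. Its Denjoy–Wolff point is $\infty$, and its Julia set is the extended real line.

## 3. Lower bounds

### 3.1. Attracting points

**Lemma 3.1.** *Let $r_0<1$. After conjugating by rotations, along any path in $\{|f'(0)|\le r_0\}$ each Taylor coefficient of $f$ and each sum $\sum_ja_j^k$ has derivative $O_{r_0,k}(\|v\|)$.*

*Proof.* By the Schwarz–Pick lemma, $1-|f(\zeta)|\ge(1+c)(1-|\zeta|)$ for $|\zeta|\ge1/2$, and $|f(\zeta)|\le(1-c)|\zeta|$ for $|\zeta|\le1/2$. Also $|w(\zeta)|\le\|w\|_2|\zeta|(1-|\zeta|)^{-1/2}$. By Lemma 2.1, $b$ satisfies the same bound up to a constant. Hence $\|A\|_\infty\lesssim\|v\|$.

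Choose the rotations so that $\int\alpha=0$. Then $\|v\|_1\le(d+1)\|\alpha\|_\infty\lesssim\|v\|$. We conclude because $\dot f=ivf$ on the circle and $\sum a_j^k=\int e^{ikx}F'$. ∎

### 3.2. The multiplier

Let $\Lambda=2\pi\mathbb Z+\lambda\mathbb Z$ and $M=\max\{\epsilon/|\omega|^2:\omega\in\Lambda\setminus0\}$. Then $2\pi M$ is the largest imaginary part in the $\mathrm{SL}_2(\mathbb Z)$-orbit of $\lambda/2\pi$. So $\log M$ is $1$-Lipschitz for the hyperbolic metric $|d\lambda|/\epsilon$.

For $\epsilon\le1$ we have $1\lesssim M\le1/\epsilon$, and $\{M>1\}$ is a disjoint union of horoballs. In the one at $2\pi p/q$ we have $M=\epsilon/|\lambda_q|^2$, where $\lambda_q=q\lambda-2\pi p$.

**Proposition 3.2.** *If $\epsilon\le1$, then $|\dot\lambda|\lesssim\epsilon M^{1/4}\|v\|$, with a constant depending only on $d$.*

*Proof.* By Lemma 3.1 we may assume that $\epsilon$ is small. The lattice $\Lambda$ has covolume $2\pi\epsilon$. It has a fundamental parallelogram $\Pi$, centred at $0$, of diameter $\delta\asymp\sqrt{\epsilon M}$. Note that $\ell\lesssim\delta\lesssim1$.

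**Step 1: the size of $w$.** Let $N$ be the mean of $|w|$ on the line $y=\delta$. By duality, $N=\int w\chi$ for some $\chi$ with $|\chi|\le1$ and $|\chi'|\lesssim1/\delta$. As $\mathcal Lw=0$, we may replace $\chi$ by $\chi-\chi(F-\theta)$. By (2.2), this function is $O(\min(1,\epsilon/(\delta\rho)))$. Therefore
$$N\lesssim\|w\|_2\sqrt{\epsilon/\delta}\asymp\ell M^{-1/4}\|v\| .$$
It remains to show that $|\dot\lambda|\lesssim N\delta$.

**Step 2: lattice sums.** Let $u$ be harmonic and $2\pi$-periodic on $\{\operatorname{Im}z>h_0\}$, with the horizontal means of $|u|$ at most $N_u$. We claim that
$$\Big|\sum_{n\ge0}\big(u(z+n\lambda)-u(i\infty)\big)\Big|\lesssim N_u\,\delta/\epsilon\qquad\text{for }\operatorname{Im}z\ge h_0+3\delta.\tag{3.1}$$
Representing $u$ as a Poisson integral, it is enough to treat $u=\sinh y/(\cosh y-\cos x)$ at a point with $\operatorname{Im}z\ge2\delta$.

The sets $z+n\lambda+\Pi$, $n\ge0$, tile a subset of $\mathbb C/2\pi\mathbb Z$ which differs from a half-cylinder only within a band of width $2\delta$. On each horizontal circle, $u-1$ has mean zero and $|u-1|$ has mean at most $2$. So the integral of $u-1$ over this subset is $O(\delta)$.

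As $\Pi$ is symmetric, the mean of $u$ on a tile differs from its central value by $O(\delta^2\sup|\nabla^2u|)$. On the cylinder we have $|\nabla^2u|\lesssim|z|^{-3}$, and the integral of $|z|^{-3}$ over $\{y>\delta\}$ is $O(1/\delta)$. Tiles have area $2\pi\epsilon$, and (3.1) follows.

**Step 3: the size of $b$.** For $y\ge\delta$ we have $|F'-1|\lesssim\epsilon/y^2$ and $|F''|\lesssim\epsilon/y^3$. So $F$ is univalent on $H=\{y>C_0\delta\}$ for large $C_0$, and $F(H)\subset H$. The Koenigs map $\kappa=\lim(F^n-n\lambda)$ is then univalent on $H$. It satisfies $\kappa\circ F=\kappa+\lambda$, and $\kappa(z)-z\to0$ at $i\infty$.

Let $\{\operatorname{Im}z>h_0\}$ be the largest such half-plane in $\kappa(H)$, and let $\Psi=\kappa^{-1}$. The function $\operatorname{Im}(F\circ\Psi-\Psi)$ is positive and harmonic, with mean $\epsilon$. For this function the sum in (3.1) telescopes, and gives
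$$|\operatorname{Im}(\Psi(z)-z)|\lesssim\delta\qquad\text{for }\operatorname{Im}z\ge h_0+3\delta .$$
Hence $|\Psi'|\lesssim1$ for $\operatorname{Im}z\ge h_0+4\delta$.

Take $z_*\in\partial\kappa(H)$ with $\operatorname{Im}z_*=h_0$, and let $z_1=\Psi(z_*+4i\delta)$. Koebe's one-quarter theorem gives $|\kappa'(z_1)|(\operatorname{Im}z_1-C_0\delta)\le16\delta$. Thus $\operatorname{Im}z_1\lesssim\delta$, and so $h_0\le C\delta$. It follows that $\Psi(\{\operatorname{Im}z>h_0+3\delta\})$ contains a half-plane $\{y>C_1\delta\}$.

By Littlewood's subordination theorem, the means of $|w\circ\Psi|$ are at most $N$. Lemma 2.1 and (3.1) now give, after increasing $C_1$,
$$|b|\lesssim N\delta/\epsilon,\qquad|w|\lesssim N/\delta\qquad\text{on }\{y>C_1\delta\}.\tag{3.2}$$

**Step 4: residues.** We may assume $\int\alpha=0$. Put $V=A\circ f-F'A$, so that $v=V+\bar V$ on the circle. The function $v=\dot f/(if)$ is rational in $\zeta$ and equals $\dot\lambda$ at $0$. By reflection, $V$ is rational, with $V(0)=0$ and $V(\infty)=\overline{\dot\lambda}$. Its poles are among the $a_j$ and $1/\bar a_j$.

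Let $U$ range over the components of the union of the discs $\{|z-x_j|<c\delta\}$ in the cylinder. Here $c$ is a small constant, so that each $U$ is simply connected. Since $\epsilon\ll\delta$, we have
$$2\pi|\dot\lambda|=\Big|\sum_U\oint_{\partial U}V\,dz\Big| .$$

Fix $U$, and a point $z_0$ above it at height $2C_1\delta$. By the argument principle $\oint_{\partial U}F'dz=0$. So we may replace $V$ by $\tilde V=V+A(z_0)(F'-1)$. By (3.2), on the disc of radius $c\delta$ about $z_0$,
$$|\tilde V'|=|F'w+F''(A-A(z_0))|\lesssim N/\delta .$$
Now $\tilde V'$ is a polynomial in $\zeta$ of degree at most $4d$, divided by $\prod(\zeta-a_j)^2(1-\bar a_j\zeta)^2$. The modulus of this denominator is constant, up to a bounded factor, on the union of that disc and $\partial U$. The supremum of a polynomial of bounded degree grows by a bounded factor when a disc is enlarged by a bounded factor. Therefore $|\tilde V'|\lesssim N/\delta$ on $\partial U$ as well, and
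$$\Big|\oint_{\partial U}\tilde V\,dz\Big|=\Big|\oint_{\partial U}(z-z_0)\tilde V'\,dz\Big|\lesssim N\delta.\qquad∎$$

### 3.3. Parabolic points

**Lemma 3.3.** *Let $t_0=1-|\zeta_0|\le1/2$, and suppose that $1-|f(\zeta_0)/\zeta_0|\ge ct_0$. Then $|b''(\zeta_0)|\le C(c)\|w\|_2\,t_0^{-5/2}$.*

*Proof.* The functional $\chi\mapsto\chi''(\zeta_0)$ on $H^2_0$ is represented by $k=-\sum j^2\bar\zeta_0^j\zeta^j$. Let $k_\infty=\sum_{n\ge0}\mathcal L^nk$, which converges geometrically. Since $\mathcal Lw=0$,
$$b''(\zeta_0)=\langle w,k_\infty\rangle=\langle w,\,k_\infty-(\mathcal Lk_\infty)\circ f\rangle .$$
The last vector has squared norm $\|k_\infty\|_2^2-\|k_\infty-k\|_2^2\le2|\langle k_\infty,k\rangle|$. Hence
$$|b''(\zeta_0)|^2\le2\|w\|_2^2\sum_{n\ge0}|(k\circ f^n)''(\zeta_0)|.\tag{3.3}$$
By Cauchy's estimate, the $n$-th term is $\lesssim t_0^{-2}o_n$. Here $o_n$ is the oscillation of $k\circ f^n$ on the hyperbolic unit ball about $\zeta_0$.

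The Schwarz–Pick lemma for $f(\zeta)/\zeta$ gives
$$1-|f(\zeta)/\zeta|\gtrsim t_0^2(1-|\zeta|)\,|1-\bar\zeta_0\zeta|^{-2}.\tag{3.4}$$
Let $\zeta_n=f^n(\zeta_0)$ and $t_n=1-|\zeta_n|$. While $|\zeta_n|\ge1/2$, the number $\eta_n=t_0^2t_n|1-\bar\zeta_0\zeta_n|^{-2}$ satisfies $\eta_n\le t_n$ and $\eta_n\lesssim t_{n+1}-t_n$. Thus
$$o_n\lesssim\frac{t_n}{|1-\bar\zeta_0\zeta_n|^4}\le\frac{\eta_n}{t_0^2t_n^2}\lesssim t_0^{-2}\Big(\frac1{t_n}-\frac1{t_{n+1}}\Big).$$
These terms sum to $O(t_0^{-3})$. Afterwards the image of the ball lies in a fixed compact disc. There $|k|\lesssim|\zeta|$ and, by (3.4), $|f|\le(1-c't_0^2)|\zeta|$. So the remaining $o_n$ sum to $O(t_0^{-2})$, and (3.3) gives the result. ∎

**Corollary 3.4.** *Fix $p/q$ and $K$. Suppose that $R(f)\le K$ and that $\lambda$ lies in a small enough horoball at $2\pi p/q$. Then on each interval $[-K,K]\times\{m\}$, the velocity $\tilde\alpha$ differs from a quadratic polynomial by a function of $C^{1/2}$ norm $O_K(\|v\|)$.*

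*Proof.* Replacing $f$ by $f^q$ does not change $b$, and multiplies $\|w\|_2$ by $\sqrt q$. Since $\operatorname{Im}T^q(i)>1$ on each sheet, compactness shows that $f^q$ satisfies the hypothesis of Lemma 3.3 at $s=i$, with a uniform constant. By (3.4) it does so on the whole box $|\operatorname{Re}s|\le K+1$, $0<\operatorname{Im}s\le1$.

As $\|w\|_2\asymp\sqrt\ell\,\|v\|$, the third $s$-derivative of $A/\ell$ is $O(\|v\|(\operatorname{Im}s)^{-5/2})$ on this box. Subtract the quadratic Taylor polynomial at $i$ and integrate twice. The derivative of the remainder is $O(\|v\|(\operatorname{Im}s)^{-1/2})$, which gives the Hölder bound. ∎

### 3.4. Short paths do not change limits

**Proposition 3.5.**
1. *Every Cauchy sequence has a subsequence converging to a point of $\widehat{\mathcal B}_d$.*
2. *If $f_n\to\xi\in\widehat{\mathcal B}_d$ and $d_{\rm WP}(f_n,\hat f_n)\to0$, then $\hat f_n\to\xi$.*

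*Proof.* (1) By Lemma 3.1, along a Cauchy sequence either $|f'(0)|$ stays away from $1$, or $\epsilon\to0$. In the first case a subsequence converges to an attracting point.

In the second case we use Proposition 3.2, which shows that $M^{-1/4}$ is Lipschitz along paths in $\{\epsilon\le1\}$. So $M^{-1/4}$ has a limit. If the limit were positive, $\lambda$ would be Cauchy for the hyperbolic metric, contradicting $\epsilon\to0$. Hence $M\to\infty$, also along short paths joining late terms. These paths stay in one horoball, so the sequence tends to some $p/q$. A subsequence then converges to a parabolic point if $R$ is bounded, and to a cone point otherwise.

(2) If $\xi$ is attracting, this follows from Lemma 3.1. Otherwise, join $f_n$ to $\hat f_n$ by paths of lengths tending to $0$. As above, these paths tend to $p/q$ uniformly.

Suppose that $\xi=(\sigma,\Delta)$ is parabolic, with map $T$. Choose $K$ large, so that $\Delta$ lies well inside $I=[-K,K]\times\mathbb Z/q$ and $T$ maps an interval of each sheet of $I$ into the interior of $I$. On each sheet, mark the points $-K,0,K$ and follow them by the conjugacies $h_t$.

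Fix a small $\eta>0$. Stop the $n$-th path when a marked point has moved by $\eta$ in the charts, or when the normalized measure and divisor have moved by $\eta$ in a metric for weak convergence. It is enough to show that this happens for only finitely many $n$. Suppose not. Along a subsequence, the stopping points converge to a parabolic point $(\hat\sigma,\hat\Delta)$, with map $\hat T$.

On each sheet, let $N_t$ be the Möbius map which agrees with $h_t$ at the three marked points. Its velocity field is the quadratic polynomial interpolating $\tilde\alpha$ at their images. By Corollary 3.4, the $t$-derivative of $N_t^{-1}\circ h_t$ is $O(\|v\|)$ on $I$. So, along a subsequence, the conjugacies at the stopping times converge uniformly on $I$ to a map $N$ which is Möbius on each sheet. We have $N\circ T=\hat T\circ N$ on an interval of each sheet, hence everywhere.

The map $N$ preserves the Denjoy–Wolff point, so $N(s,m)=(u_ms+c_m,m)$ with $u_m>0$. Comparing expansions at $\infty$ shows that $u_m=u$ and $c_m=c$ do not depend on $m$. Comparing poles gives $\hat\sigma=u^2N_*\sigma$. Both measures have mass $1$ and barycentre $0$. Therefore $N=\mathrm{id}$ and $\hat\sigma=\sigma$.

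Next, let $J=[s,s']\subset I$ have endpoints outside $\Delta$ and $\hat\Delta$, with $T(s)\ne T(s')$. Over $J$, the lift of $F_n$ increases by
$$2\pi\Delta(J)+\ell\,(T(s')-T(s)+o(1)).$$
The integer part of this quantity divided by $2\pi$ is invariant under conjugacy. Hence $\Delta(J)=\hat\Delta(J)$, and $\Delta=\hat\Delta$. So in the limit nothing has moved, a contradiction.

Finally, let $\xi$ be a cone point. Then $R\to\infty$ uniformly along the paths. Otherwise, points on them would subconverge to a parabolic point, and so would $f_n$ by the previous case. For $d=3$, it follows that the component containing $\pm(x_1-x_2)$ is constant along the paths. ∎

## 4. Upper bounds

We fix $p/q$, and call $f$ *radial* if $\theta=2\pi p/q$ and $\epsilon$ is small.

### 4.1. Reduction to radial maps

We use the following consequence of [CJY, Lemma 2.2]. Suppose that a simply connected domain $\Omega$ is mapped properly, with degree at most $k$, onto a hyperbolic ball of radius $2r$. Then each component of the preimage of the concentric ball of radius $r$ has hyperbolic diameter at most $C(k,r)$ in $\Omega$.

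**Proposition 4.1.** *If $\lambda$ is in the horoball at $2\pi p/q$ and $M$ is large, then $f$ is within distance $O(M^{-1/4})$ of a radial map.*

*Proof.* Let $\kappa:\mathbb D\to\mathbb C$ be the Koenigs function, with $\kappa\circ f=e^{i\lambda}\kappa$. Dividing $\Lambda$ by $\lambda_q$, we identify the quotient torus $\mathbb C^*/e^{i\lambda\mathbb Z}$ with $\mathbb C/(\mathbb Z+\tau\mathbb Z)$, where $\operatorname{Im}\tau=2\pi M$. Radial maps correspond to a vertical line in the $\tau$-plane.

The critical orbits give at most $d-1$ points of the torus. So there is a horizontal annulus of height $2\pi M/d$ which avoids them. An affine deformation of its middle third, with bounded dilatation, changes $\tau$ by any prescribed amount of modulus at most $cM$.

We claim that such a deformation has length $O(M^{-1/4})$. Granting this, we repeat the operation so as to increase $\operatorname{Im}\tau$ geometrically, until the vertical line is within reach. The total length is $O(M^{-1/4})$.

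At each time, the velocity is given by a bounded invariant Beltrami coefficient $\mu$. It is supported over a horizontal annulus having, on both sides, collars of modulus $\asymp M$ free of critical orbits. We must show that $\|v\|\lesssim M^{-1/4}$.

The annulus with its collars lifts to $q$ strips in $\mathbb C^*$. These strips are simply connected and avoid the images of the critical orbits. So the local inverse of $\kappa$ at $0$ extends to them, by pulling back under $f$. Let $E$ be the image of the middle strips. Then $f:E\to E$ is bijective, and $\mu$ vanishes outside $\bigcup f^{-N}E$. By the Schwarz–Pick lemma, $f^q$ moves points of $E$ by hyperbolic distance $O(1/M)$. Thus $B=f^q/\zeta$ satisfies
$$|1-B(Z)|\lesssim(1-|Z|)/M\qquad\text{for }Z\in E,\ |Z|\ge1/4.\tag{4.1}$$

*The shape of $E$.* Put $\delta=\sqrt{\epsilon M}\le1$. The Herglotz representation gives
$$\frac{1+B}{1-B}=\sum_{\xi}c_\xi\frac{\xi+\zeta}{\xi-\zeta}+ic',\qquad c_\xi>0,$$
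where $\xi$ runs over the fixed points of $f^q$ on the circle. Since $B(0)=e^{i\lambda_q}$, we have $\sum c_\xi\asymp M$ and $|c'|\lesssim M/\delta$. By (4.1), each $Z\in E$ either satisfies $1-|Z|\ge c\delta$, or lies in a Stolz angle of bounded opening at some $\xi$. In particular $\mathfrak m(E)<\infty$.

Let $\mathfrak d(Z)=y(fZ)-y(Z)$. On $E$ we have $\mathfrak d(Z)\lesssim(1-|Z|)/M$. This follows from (4.1) for $|Z|\ge 1/4$, and from $\mathfrak d\lesssim\epsilon\le1/M$ otherwise. If $1-|Z|\ge c\delta$, we also have $\mathfrak d(Z)\lesssim\sum_j\epsilon_j(1-|Z|)|e^{ix_j}-Z|^{-2}$. Summing over dyadic scales, any hyperbolically $1$-separated set $\{Z_i\}\subset E$ satisfies
$$\sum_i\mathfrak d(Z_i)\lesssim\delta/M+\epsilon/\delta=2\ell/\sqrt M.\tag{4.2}$$

*The first preimages.* For $X\in E$, let $X^-$ be its preimage in $E$. By (2.1), the heights of the other preimages sum to $\mathfrak d(X^-)$. So they are $O((1-|X|)/M)$, whereas $1-|X^-|\asymp1-|X|$.

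Take a maximal $1$-separated set $\{X_i\}\subset E$. The $X_i^-$ are also $1$-separated. Let $\{Y_k\}$ be all the other preimages of the $X_i$. By (4.2), $\sum y(Y_k)\lesssim\ell/\sqrt M$.

By [CJY], each point of $f^{-1}E\setminus E$ is within bounded distance of a preimage of some $X_i$. For large $M$, comparing heights shows that this preimage is not $X_i^-$. So the balls $\mathbb B_k$ of a fixed radius $C$ about the $Y_k$ cover $f^{-1}E\setminus E$.

*Further preimages.* For large $M$, the map $f$ sends the ball of radius $2C$ about $Y_k$ to heights above those of this ball. As $f$ increases heights, the iterated preimages of the ball are pairwise disjoint. So any chain of their components meets each critical point at most once, and $f^n$ has degree at most $2^{d-1}$ on each component.

By [CJY] again, the components of $f^{-n}\mathbb B_k$ have bounded diameter. Each contains a point of $f^{-n}(Y_k)$, so (2.1) gives $\mathfrak m(f^{-n}\mathbb B_k)\lesssim y(Y_k)$. Therefore
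$$\mathfrak m(f^{-N}E)\le\mathfrak m(E)+O(N\ell/\sqrt M).$$
Lemma 2.2 and $L\asymp\ell$ give $\|v\|^2\lesssim M^{-1/2}$. ∎

### 4.2. Moving the zeros

Put $y_k=\min(1,\sqrt{\epsilon_k})$, $y_*=\min y_k$, $\epsilon_*=y_*^2$, and
$$W=\sum_k\frac{y_*}{y_k}\sqrt{P_k/F'} .$$
We have $|P_k'|\lesssim P_k^{3/2}/y_k$ and $\int\min(1,P_k)\lesssim y_k$. Hence
$$y_*\sum_k|P_k'|\lesssim P\sqrt{F'}\,W,\qquad\|W\|_2^2\lesssim y_*.\tag{4.3}$$

**Lemma 4.2.**
1. *Let $\epsilon_j\le1$ and $v=\epsilon_*\partial_{\epsilon_j}F$. Then $|v|/F'\lesssim y_*\psi$, where $\psi=y_*/(y_*+\rho_j)$. If $|\alpha\circ F|\le Ky_*F'/\sqrt P$, then $|\phi|\lesssim(1+K)W$.*
2. *Let $\epsilon\le1$. Moving the positions linearly by amounts $t_j$, with $\theta$ and the weights fixed, gives a path of length*
$$\lesssim\frac{\max|t_j|}{\sqrt{y_*\ell}}+\frac1{\sqrt\ell}\sum_{j\ne k}\max\Big(1,\frac{y_k}{y_j}\Big)\int_0^1\frac{|t_j-t_k|\,dt}{\operatorname{dist}(x_j(t),x_k(t))^{1/2}} .$$
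*For $|t_j|\le1$, each integral is $O(|t_j-t_k|^{1/2})$.*

*Proof.* (1) By (2.2), $|v|\lesssim\epsilon_*/\rho_j$ and $F'\gtrsim1+\epsilon_*/\rho_j^2$, which gives the first bound. Also $|v'|/F'\lesssim W$ and $|v|\lesssim y_*\sqrt P\le y_*F'/\sqrt P$. Now apply (2.4) and (4.3).

(2) Here $v=-\sum t_jP_j$. Since $\sum_nP\circ F^n/(F^{n+1})'=1$, formula (2.3) gives $|\alpha|\le\max|t_j|$. By (2.4),
$$\phi=\frac{F''\,\alpha\circ F-\sum_jt_jP_j'}{F'^2}-\sum_{j\ne k}(t_j-t_k)\frac{P_j'P_k}{F'^2}.$$
The first term is $O(\max|t_j|\,W/y_*)$. Using $P_jP_k/F'^2\le\min(1,\sqrt{P_k/P_j})$, we get
$$\frac{|P_j'|P_k}{F'^2}\lesssim\frac{\max(1,y_k/y_j)}{\max(\rho_j,\rho_k)}.\tag{4.4}$$
Taking $L^2$ norms concludes the proof. ∎

### 4.3. Raising small weights

Let $f$ be radial. Put $G=F^q$, $r=G'-1\ge P$ and $B=f^q/\zeta$. The function $\gamma(x)=|B(e^{ix})-1|$ is the chordal distance from $x$ to $Gx$. The Pick kernel of $B$ is positive, and its diagonal on the circle is $r$. As $B(0)=e^{-q\epsilon}$, the Cauchy–Schwarz inequality for this kernel gives
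$$|B(e^{iGx})-B(e^{ix})|\le\sqrt{r(x)\,r(Gx)}\;\gamma(x),\qquad\gamma\lesssim\ell\sqrt r.\tag{4.5}$$
We also have $r\gtrsim\epsilon$. For a large constant $K_0$ and a small constant $c_0$, define
$$\mathcal E=r+K_0^2\gamma^2/y_*^2,\qquad\omega=\min(\mathcal E,c_0)^{-1/2}.$$
The function $\omega$ is large where orbits both move slowly and expand little. The next lemma says that an orbit can only enter this region at the price of a corresponding expansion.

**Lemma 4.3.** *For $n\ge0$ and $1\le i\le q$,*
$$\omega(G^nx)^2\le2\,(G^n)'(x)\,\omega(x)^2,\qquad\omega(F^ix)^2\lesssim(F^i)'(x)\,F'(x)/P(x).$$

*Proof.* Since $|F''|\lesssim P^{3/2}/y_*$, the chain rule shows that the derivative of $r^{-1/2}$ is $O(1/y_*)$ where $r\le4$.

Let $O=\{\mathcal E<c_0\}$, take $X\in O$, and put $J=[X-3\gamma(X),X+3\gamma(X)]$. As $\gamma\le y_*\sqrt{\mathcal E}/K_0$, the function $r$ varies on $J$ by $O(r(X)\mathcal E(X)/K_0)$. So the displacement $Gx-x$ varies on $J$ by a factor $1+O(c_0)$. It follows that $\mathcal E\le2\mathcal E(X)$ on $J$, and that $J$ contains $GX$ and a $G$-preimage $X^-$ of $X$.

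Expansion gives $\gamma(GX)\ge\gamma(X)$. For large $K_0$ we therefore have
$$\mathcal E(GX)\ge\mathcal E(X)\,(1-Cr(X)/K_0)\ge\mathcal E(X)/G'(X).\tag{4.6}$$

Now let $F^ix=X\in O$. The point $x^-=F^{q-i}X^-$ is an $F^i$-preimage of $X$ with $(F^i)'(x^-)\le1+2\mathcal E(X)$. Recall that $\mathcal L^i1=1$. So either $x=x^-$, or $1/(F^i)'(x)\le2\mathcal E(X)$. In the first case $P(x)\le2\mathcal E(X)$. This proves the second inequality, which is trivial when $F^ix\notin O$.

Taking $i=q$, the same alternative shows that $\omega(Gx)^2\le2G'(x)/c_0$ whenever $x\notin O$. Apply this at the last time before $n$ when the orbit is outside $O$, if there is one, and apply (4.6) afterwards. This gives the first inequality. ∎

For a function $u$ on $\mathbb T$, put $Su=\sum_{n\ge0}|u\circ G^n|/(G^n)'$. Splitting (2.3) into residue classes modulo $q$, the second inequality of Lemma 4.3 shows that, for $1\le k\le2$,
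$$S(v/F')\le K\omega^k\quad\Longrightarrow\quad|\alpha\circ F|\lesssim K\,(F'/\sqrt P)^k.\tag{4.7}$$

**Proposition 4.4.** *Let $f$ be radial, $\Theta=1+\log(\epsilon/\epsilon_*)$ and $v=\epsilon_*\partial_{\epsilon_j}F$. Then $|\phi|\lesssim\Theta W$, and so $\|v\|\lesssim\Theta\,(\epsilon_*/\epsilon)^{1/4}$.*

*Proof.* By Lemma 4.2(1) and (4.7), it is enough to prove that $S\psi\lesssim\Theta\omega$. Note that $\psi\le1$ and $\psi^2\lesssim r$.

Fix $x$ and a small constant $c$. The $k$-th *epoch* is the set of $n$ with $e^{ck}\le(G^n)'(x)<e^{c(k+1)}$. Let $\bar\omega$ be the maximum of $\omega(G^nx)$ over it. By Lemma 4.3, $\bar\omega\lesssim e^{ck/2}\omega(x)$. So it is enough to show that the sum of $\psi(G^nx)$ over an epoch is $O(\Theta\bar\omega)$.

Discard the last point of the epoch, and let $N$ points remain. On them $\sum r\le2c$. By (4.5), their steps all have the same direction and comparable sizes $\asymp\gamma$. Moreover $r\gtrsim\max(\gamma^2/\epsilon,\epsilon)$, so that
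$$N\lesssim\epsilon/\gamma^2\qquad\text{and}\qquad N\gamma\lesssim1 .$$

Suppose first that $r\ge\gamma^2/y_*^2$ at all these points. Then $\omega\gtrsim r^{-1/2}$, so $\psi\lesssim r\bar\omega$, and the sum is $O(\bar\omega)$.

Otherwise $y_*/\gamma\lesssim\bar\omega$. The points wind around the circle a bounded number of times. So, for $i\ge C$, the $i$-th closest one to $x_j$ has $\psi\lesssim y_*/(i\gamma)$. Let $i_0=C+y_*^2/\gamma^2$. Since $\sum\psi^2\lesssim1$, the closest $i_0$ points contribute $O(\sqrt{i_0})=O(\bar\omega)$. The others contribute $O\big((y_*/\gamma)(1+\log^+(N/i_0))\big)=O(\Theta\bar\omega)$. ∎

### 4.4. Rescaling and translating clusters

**Proposition 4.5.** *Let $f$ be radial, with all $\epsilon_j\ge\eta\epsilon$.*
1. *Let $0<D\le1$, and let $\beta$ be a real $2\pi/q$-periodic function with $|\beta'|\le1$ and $|\beta''|\le1/D$. The vector given by $\dot\theta=0$, $\dot x_j=\beta(x_j)$, $\dot\epsilon_j=2\beta'(x_j)\epsilon_j$ has norm $O_\eta((\ell/D)^{1/4})$.*
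2. *If $x_j=x_k$, the vector $\epsilon(\partial_{\epsilon_j}-\partial_{\epsilon_k})$ has norm $O_\eta(\ell^{1/4})$.*

*Proof.* Constants may now depend on $\eta$. We have $P\asymp\epsilon/\rho^2$. In case (2), put $\beta=0$ and $D=1$. Define
$$v_1=v-\beta\circ F+F'\beta,\qquad v_2=v'+F''\beta,\qquad\chi=\min\big(1,(\rho+\epsilon/\rho)/D\big).$$
We first show that
$$|v_1|\lesssim(\epsilon/\rho)\chi,\qquad|v_2|\lesssim(\epsilon/\rho^2)\chi.\tag{4.8}$$
In case (2), this follows from $|Q_j-Q_k|\lesssim\epsilon^2/\rho^3$ and $|Q_j'-Q_k'|\lesssim\epsilon^2/\rho^4$. In case (1), the periodicity of $\beta$ gives
$$v_1=\sum_j\big[(\beta-\beta(x_j))P_j-2\beta'(x_j)\epsilon_jQ_j\big]-\big[\beta(x+\textstyle\sum g_j)-\beta(x)\big],$$
$$v_2=\sum_j\big[(\beta-\beta(x_j))P_j'-2\beta'(x_j)\epsilon_jQ_j'\big].$$
If $\chi$ is bounded below, (4.8) follows from (2.2). Otherwise $\rho\gg\epsilon$. With $t=x-x_j\in[-\pi,\pi]$, we then have
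$$g_j\approx-\frac{2\epsilon_j}t,\quad P_j\approx\frac{2\epsilon_j}{t^2},\quad Q_j\approx\frac2t,\quad P_j'\approx-\frac{4\epsilon_j}{t^3},\quad Q_j'\approx-\frac2{t^2},$$
with relative errors $O(|t|+\epsilon/|t|)$. In the terms of index $j$, replace each difference quotient of $\beta$ by $\beta'(x_j)$. This changes the quotient by $O(\min(1,(|t|+\epsilon/\rho)/D))$. The main terms are
$$\beta'(x_j)\,(2-4+2)\,\epsilon_j/t=0\qquad\text{and}\qquad\beta'(x_j)\,(-4+4)\,\epsilon_j/t^2=0,$$
and the errors satisfy (4.8).

Put $\varrho=(\ell/D)^{1/4}$ and $\Xi=F'/\sqrt P$. Then $\chi\le\chi^{1/4}\lesssim\varrho\,\Xi^{1/4}$. Therefore
$$|v_1|\lesssim\ell\varrho\,\Xi^{5/4},\qquad|v_1|/F'\lesssim\ell\varrho\min(1,r^{3/8}).$$
By (4.5) we have $\mathcal E\lesssim r$, so $\min(1,r^{3/8})\lesssim(1-1/G')\,\omega^{5/4}$. Lemma 4.3 gives
$$S(v_1/F')\lesssim\ell\varrho\,\omega^{5/4}\sum_n\Big(1-\frac1{G'\circ G^n}\Big)\big((G^n)'\big)^{-3/8}\lesssim\ell\varrho\,\omega^{5/4}.$$
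The last sum telescopes because $1-1/t\lesssim1-t^{-3/8}$ for $t\ge1$.

The function $\alpha_1=\alpha-\beta$ solves $\alpha_1\circ F-F'\alpha_1=v_1$. So (4.7) gives $|\alpha_1\circ F|\lesssim\ell\varrho\,\Xi^{5/4}$. Since $|F''|\lesssim P^{3/2}/\ell$, we obtain
$$|\phi|=\Big|\frac{v_2}{F'}+\frac{F''}{F'^2}(\alpha_1\circ F-v_1)\Big|\lesssim\varrho\,P^{7/8}F'^{-3/4}.$$
The square of the right side is $\lesssim\varrho^2\min\big((\ell/\rho)^{1/2},(\ell/\rho)^{7/2}\big)$, whose integral is $O(\varrho^2\ell)$. As $L\asymp\ell$, the proof is complete. ∎

## 5. The completion

**Proposition 5.1.** *If $f_n$ and $\hat f_n$ converge to the same point $\xi\in\widehat{\mathcal B}_d$, then $d_{\rm WP}(f_n,\hat f_n)\to0$.*

*Proof.* We may pass to subsequences freely.

**Case 1: $\xi=(g,S)$ is attracting.** Add $t\in[0,t_0]$ to the weights of the zeros which tend to the circle, with $t_0$ small. Along this path $F'\ge1+c$ and $\epsilon_*\ge t$. For the vectors of Lemma 4.2(1), formula (2.3) gives $|\alpha|\lesssim y_*$. So the speed is $O(t^{-3/4})$ and the length is $O(t_0^{1/4})$. The endpoints converge in $\mathcal B_d$ to a map depending only on $\xi$ and $t_0$. Let $t_0\to0$.

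In the remaining cases, Propositions 4.1 and 3.5(2) allow us to assume that both sequences are radial. Add $t\epsilon$ to every weight, for $t\in[0,t_0]$. By Proposition 4.4, this path has length
$$\lesssim\int_0^{t_0}(1+|\log t|)\,t^{-3/4}dt,$$
which tends to $0$ with $t_0$. The new sequences again have a common limit of the same kind. So we may also assume that all weights satisfy $\epsilon_j\ge\eta\epsilon$ for a fixed $\eta>0$.

**Case 2: $\xi=(\sigma,\Delta)$ is parabolic.** Enumerate $\Delta$ as $(s_j,m_j)$. Share the mass of each atom of $\sigma$ equally among the indices at that point, obtaining numbers $e_j>0$. Let $f^\epsilon$ be the radial map given by (1.1).

The curve $\epsilon\mapsto f^\epsilon$ has finite length as $\epsilon\to0$. Indeed, Proposition 4.5(1), with $\beta=x-2\pi m/q$ near $2\pi m/q$, bounds its speed by $O(\ell^{1/4})$ per unit of $\log\ell$.

We now join $f_n$ to $f^{\epsilon(f_n)}$ in three steps. First we move the positions by $o(\ell)$, using Lemma 4.2(2). Then we exchange weight between equal positions, using Proposition 4.5(2). Finally we adjust the weights by $o(\epsilon)$, using Proposition 4.4. Each step has length $o(1)$. The same applies to $\hat f_n$.

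**Case 3: $\xi$ is a cone point.** Let $\mathcal C\subset\mathbb T^{d-1}$ be the set of configurations of positions which are distinct modulo $2\pi/q$. Fix such a configuration, give its points equal weights, and let $\epsilon\to0$. By Proposition 4.5(1), the resulting radial maps converge in the completion, and the limit depends only on the component $U$ of $\mathcal C$. Call this limit $*_U$.

We may assume that the indices split into at least two *clusters*: the ratio $\operatorname{dist}(x_j-x_k,\frac{2\pi}q\mathbb Z)/\ell$ is bounded within a cluster, and tends to infinity between different clusters. We use two operations.

*Separating the clusters.* Let $D$ be the smallest gap between clusters in $\mathbb R/\frac{2\pi}q\mathbb Z$. Translate the clusters so that the gaps move linearly to equal gaps, in time $t\in[0,1]$. At time $t$, this motion is given by a function $\beta$ which is constant near each cluster, with $|\beta'|\lesssim(D+t)^{-1}$ and $|\beta''|\lesssim(D+t)^{-2}$. By Proposition 4.5(1), the length is
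$$\lesssim_\eta\int_0^1\ell^{1/4}(D+t)^{-5/4}dt\lesssim(\ell/D)^{1/4}.\tag{5.1}$$
This is $o(1)$, so we may assume that the gaps are bounded below.

*Changing the shape of a cluster.* Fix a small $\varsigma>0$. Shrink one cluster, multiplying its size by $\varsigma$ and its weights by $\varsigma^2$. By Proposition 4.5(1), this has length $O_\varsigma(\ell^{1/4})=o(1)$. The other clusters keep the total weight comparable to its former value.

Now change the shrunken cluster to any prescribed shape, moving its positions by $O(\varsigma\ell)$ and its weights by $O(\varsigma^2\epsilon)$. By Proposition 4.4 and Lemma 4.2(2), this has length $O(\sqrt\varsigma\,|\log\varsigma|)+o(1)$. The constant depends on the shapes but not on $\varsigma$. Note that pairs $j,k$ in different clusters contribute only $O(\sqrt\ell)$ in Lemma 4.2(2). Then restore the scale of the cluster, with length $o(1)$. As $\varsigma$ is arbitrary, the shape can be changed at arbitrarily small cost.

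Fix a large $K$, and apply this to each cluster in turn. We make all weights equal and all positions $K\ell$-separated modulo $2\pi/q$, in any chosen order within each cluster. Then we separate the individual positions. By (5.1) this has length $O(K^{-1/4})$, with a constant depending only on $d$ and $q$, since the weights are equal. Letting $K\to\infty$, we conclude:

> $f_n$ converges in the completion to $*_U$, for every component $U$ obtained by splitting its clusters.

If $d=3$, the two clusters are single points, and $U$ is determined by $\xi$ up to relabelling. This proves the proposition in this case.

If $d\ge4$, apply the conclusion to a fixed configuration with equal weights in which exactly one pair of positions coincides modulo $2\pi/q$. It has $d-2\ge2$ clusters. So $*_U=*_{U'}$ for the two components adjacent to it. Any two components of $\mathcal C$ are joined by a chain of such adjacencies. Hence all the points $*_U$ coincide. ∎

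*Proof of Theorem 1.1.* Every point of $\widehat{\mathcal B}_d$ is the limit of a sequence in $\mathcal B_d$, directly from the definitions. By Proposition 5.1, a convergent sequence is Cauchy, and two sequences with the same limit are equivalent. By Proposition 3.5(1), a Cauchy sequence $f_n$ has a convergent subsequence $f_{n_k}$. Since $d_{\rm WP}(f_k,f_{n_k})\to0$, Proposition 3.5(2) shows that the whole sequence converges. It also shows that equivalent sequences have the same limit. ∎

*Proof of Corollary 1.2.* The first assertion is immediate. Given $\xi_k\in\mathcal P_{p/q}$, choose $f_k\in\mathcal B_d$ tending to $p/q$ such that $f_k$ is within $1/k$ of $\xi_k$, both for $d_{\rm WP}$ and in terms of the data (1.1). By Theorem 1.1, $\xi_k$ converges to a parabolic point exactly when its data converge to those of that point. If instead the spread of $\xi_k$ tends to infinity, then $\xi_k$ accumulates at the cone points and nowhere else. ∎

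## 6. The metric on the parabolic strata

Fix $T\in\mathcal P^\circ_{p/q}$, and work in an orbifold chart. Maps of $\mathcal B_d$ near $T$ have coordinates $(\ell,\vartheta,s_j,e_j)$. Let $\Pi(f)=(s_j,e_j)\in\mathcal P^\circ_{p/q}$.

**Lemma 6.1.** *For each tangent vector $v_0$ at $T$, the function $\alpha_0$ exists. Let $f_n\to T$, and let $v_n$ be tangent vectors at $f_n$ with $d\Pi(v_n)\to v_0$. Then $\liminf\|v_n\|\ge\|v_0\|_{\mathcal P}$. If $f_n$ is radial and $\dot\lambda=0$, then $\|v_n\|\to\|v_0\|_{\mathcal P}$.*

*Proof.* Consider first the radial case with $\dot\lambda=0$. The weights are comparable, and the positions are at distance $\gtrsim\ell$ from each other. By Proposition 4.4, the proof of Lemma 4.2(2) and (4.4),
$$|\phi_n|\lesssim\ell/(\ell+\rho).\tag{6.1}$$
In particular $\|v_n\|$ is bounded. Every $v_0$ arises from such a sequence.

In the general case we may assume that $\|v_n\|$ is bounded. Recall that $M\le\ell^{-2}$ and $|\vartheta|\le M^{-1/2}$. Proposition 3.2 gives
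$$|\dot\ell|\lesssim\ell M^{1/4}\to0,\qquad|\dot\vartheta|\lesssim\ell M^{1/4}+M^{-1/4}\to0 .$$
By Section 2.3, the velocity of $F_n$ in the charts therefore converges to $v_0$, together with its derivative, away from the poles of $T$. By the implicit function theorem, the repelling periodic points of $T$ persist for $f_n$, and their velocities converge to their velocities under $v_0$.

These points are dense in $X_q$. By Corollary 3.4, the functions $\tilde\alpha_n$ are locally equicontinuous modulo quadratic polynomials. Those polynomials stay bounded, since $\tilde\alpha_n$ converges at three periodic points of each sheet. Hence $\tilde\alpha_n$ converges locally uniformly, and the limit is the required function $\alpha_0$.

Formula (2.4) holds in the charts, so $\phi_n\to\phi_0$ away from the poles. By (2.2) and dominated convergence, $2\pi L/\ell\to\int\log T'\,ds$. Fatou's lemma now gives the inequality. In the radial case, (6.1) gives convergence. ∎

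*Proof of Theorem 1.3.* By Lemma 6.1 and a diagonal argument, the pressure form is finite and continuous.

Suppose that $\|v_0\|_{\mathcal P}=0$, so that $v_0'+T''\alpha_0=0$. Then $\alpha_0$ is rational on each sheet containing a pole. The equation $\alpha_0\circ T-T'\alpha_0=v_0$ shows that it is rational on the other sheets as well. Differentiating this equation gives $\alpha_0'\circ T=\alpha_0'$. As $T^q$ has degree at least $2$, the function $\alpha_0'$ is a constant $u$.

Since $v_0$ vanishes at $\infty$, we get $\alpha_0=us+c$ with $c$ independent of the sheet. Comparing poles gives $\dot s_j=us_j+c$ and $\dot e_j=2ue_j$. The normalizations $\sum e_j=1$ and $\sum e_js_j=0$ force $u=c=0$. So the form is positive definite.

Lift a $C^1$ path in $\mathcal P^\circ_{p/q}$ to radial maps with a fixed $\epsilon$, and let $\epsilon\to0$. By Lemma 6.1, the lengths converge to the pressure length. By Theorem 1.1, the endpoints converge in the completion. Hence $d_{\rm WP}\le d_{\mathcal P}$.

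Conversely, Lemma 6.1 and the compactness of the unit sphere show that
$$\|d\Pi(v)\|_{\mathcal P}\le(1+o(1))\,\|v\|\qquad\text{as }f\to T,$$
uniformly in $v$. If $\xi$ and $\xi'$ are close to $T$, almost minimizing paths between nearby points of $\mathcal B_d$ stay close to $T$, by Theorem 1.1. Projecting these paths by $\Pi$ gives $d_{\mathcal P}(\xi,\xi')\le(1+o(1))\,d_{\rm WP}(\xi,\xi')$. ∎
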